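\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\O{\mathcal{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Tracy-Widom fluctuations of the Macdonald measure\\
from a signed determinantal measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Macdonald measure with the specializations $a^N$ and $b^M$.
We prove that its first row has GUE Tracy-Widom fluctuations for every fixed
$(q,t)\in[0,1)^2$, every $ab<1$ and every limiting ratio $M/N\in(0,\infty)$.
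The same limit holds for $t=q^{\beta/2}$ and $q\to1$, whatever $\beta>0$ is,
as long as $1-q\gg N^{-1/3}\log N$. The proof expresses an observable of the
first row as the average of a product of Fermi factors over a determinantal
measure which is in general signed. Its asymptotics are obtained without
positivity, from a monotonicity property of the action.
\end{abstract}

\section{Introduction}
The subject of this paper is the largest part of a random partition under the
Macdonald measure~\cite{BC}. Let $P_\lambda,Q_\lambda$ be the Macdonald
symmetric functions with parameters $q,t\in[0,1)$. For $a,b>0$ with $ab<1$ and
positive integers $M,N$, the measure is
\begin{equation}\label{mac}
\P(\lambda)=\left(\frac{(ab;q)_\infty}{(tab;q)_\infty}\right)^{MN}
P_\lambda(a^N;q,t)\,Q_\lambda(b^M;q,t),
\end{equation}
where $a^N$ stands for $N$ variables equal to $a$.

The fluctuations of $\lambda_1$ are well understood on two lines in the
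$(q,t)$ square. For $q=t$, \eqref{mac} is a Schur measure and $\lambda_1$ is a
last passage time with geometric weights. Johansson~\cite{Jo} proved that it
converges, after scaling, to the GUE Tracy-Widom distribution~\cite{TW}
\begin{equation}
F_2(s)=\det(1-K_{\rm Ai})_{L^2(s,\infty)},\qquad
K_{\rm Ai}(x,y)=\int_0^\infty {\rm Ai}(x+r){\rm Ai}(y+r)\,dr .
\end{equation}
For $t=0$, $\lambda_1$ describes a particle of the geometric
$q$-PushTASEP~\cite{MP}, whose Tracy-Widom asymptotics were studied
in~\cite{Ve,IMS}. The O'Connell-Yor and log-gamma polymers are limits of this
case.

In this paper we show that
\begin{equation}\label{intro}
\P\left(\lambda_1\le\mu+\sigma s\right)\longrightarrow F_2(s)
\end{equation}
holds in the whole square, with explicit $\mu\asymp N$ and
$\sigma\asymp N^{1/3}$ (Theorem~\ref{main}). We also show that
\eqref{intro} survives when $t=q^{\beta/2}$ and $q$ tends to $1$ more slowly
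than $1-q=N^{-1/3}\log N$. This should be contrasted with the endpoint $q=1$.
There \eqref{mac} becomes a discrete $\beta$-ensemble, and the edge law of
such ensembles is the Tracy-Widom law of index $\beta$; see~\cite{GH} for a
precise theorem.

The closest earlier work is that of Borodin~\cite{Bo}. He observed that the
average of the eigenvalue of Macdonald's difference operator does not depend
on $q$. This allows one to transfer limit theorems for the first
\emph{column} of $\lambda$ from Schur measures to Macdonald measures. For
related results see~\cite{Di,ABW}, and for Fredholm determinant formulas at
general $(q,t)$ see~\cite{BCGS}. To reach the first \emph{row} one has to
transpose the partition. The Schur weights which then appear are no longer
positive in general, and there is no random partition from which a limit
theorem could be transferred. To our knowledge, \eqref{intro} has not been
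established for general $(q,t)$.

We take our approach from Imamura and Sasamoto~\cite{IS}. They wrote the
Laplace transform of the O'Connell-Yor partition function as the integral of a
product of Fermi factors against a \emph{signed} determinantal measure, and
noted that such a measure still leads to a Fredholm determinant suited to
asymptotic analysis. Cafasso and Claeys~\cite{CC} extended this to other
polymers. Here we obtain from Borodin's observation a formula of the same kind,
\begin{equation}\label{intro2}
\E\,[\O_k(\lambda)]=\sum_\nu W(\nu)\prod_{i\ge1}f_F(\nu_i-i+1-k).
\end{equation}
The function $\O_k$ is a smoothed indicator of $\{\lambda_1\le k\}$, $f_F$ is
a Fermi function, and $W$ is a signed Schur measure.

The main work is the asymptotic analysis of \eqref{intro2}. Since $W$ is
signed, the particles far from the edge cannot be discarded by a probabilistic
bound. They enter through the poles of the transform of $f_F$, which are
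crossed when the contours are deformed. As in~\cite{BCF}, we keep the
resulting residues and estimate them. In other models the difficulty of such
deformations has led to restrictions on the parameters; see for
example~\cite{BaCo,OPR}. The action in our problem has infinitely many zeros
and poles, and we do not write down a contour explicitly. We construct one
height by height (Proposition~\ref{curve}), in a way that works for all
parameters at once.

The plan is the following. Sec.~\ref{s2} states the theorem, proves
\eqref{intro2}, and reduces the theorem to a limit of its right hand side.
In Sec.~\ref{s3} that side is written as a Fredholm determinant. The contours
are constructed in Sec.~\ref{s4} and the limit is taken in Sec.~\ref{s5}.
Sec.~\ref{s6} contains concluding remarks.

\section{Main result}\label{s2}
\subsection{Definition and result}
We write $q=e^{-\eta}$, $t=e^{-\alpha}$ and $ab=e^{-\gamma}$, allowing $\eta$
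and $\alpha$ to be infinite.

\begin{definition}
For $\Re z>0$ let
\begin{equation}\label{deff}
c_n=\frac{1-t^n}{1-q^n},\qquad f(z)=\sum_{n\ge1}c_ne^{-nz}.
\end{equation}
The function $Mf(x)+Nf(\gamma-x)$ is strictly convex on $(0,\gamma)$ and
diverges at both ends. We denote its minimizer by $\theta$, and define $\mu$
and $\sigma>0$ by
\begin{equation}
\mu=Mf(\theta)+Nf(\gamma-\theta),\qquad
2\sigma^3=Mf''(\theta)+Nf''(\gamma-\theta).
\end{equation}
\end{definition}

\begin{theorem}\label{main}
Fix $a,b>0$ with $ab<1$. Let $N\to\infty$ with $M/N$ in a compact subset of
$(0,\infty)$. Assume one of the following.
\begin{itemize}
\item[(A)] $q,t\in[0,1)$ are fixed.
\item[(B)] $t=q^{\beta/2}$ with $\beta>0$ fixed, $q\to1$, and
$(1-q)N^{1/3}/\log N\to\infty$.
\end{itemize}
Then $\P(\lambda_1\le\mu+\sigma s)\to F_2(s)$ for every $s\in\R$.
\end{theorem}

\noindent{\bf Remark.}
For $q=t$ we have $c_n=1$, and $\mu,\sigma$ are the constants of~\cite{Jo}.
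The case $q=0$ concerns the first row of the Hall-Littlewood measure. Under
either assumption the $c_n$ lie between two positive constants. Hence $\theta$
stays in a compact subset of $(0,\gamma)$, $\sigma^3\asymp N$, and
$\sigma\eta\to\infty$.

\subsection{Proof}
For $x\in\Z$ let $f_F(x)=1/(1+q^{1/2-x})$. For $q=0$ this means the indicator
of $x\le0$. Let $\lambda'$ be the transpose of $\lambda$. For an integer
$k\ge0$ we set
\begin{equation}\label{obs}
\O_k(\lambda)=\prod_{j=-\infty}^{\lambda_1}
\left[1-\big(1-t^{\lambda'_j}\big)\big(1-f_F(j-k)\big)\right],
\end{equation}
with the convention $t^{\lambda'_j}=0$ for $j\le0$.

Let $\rho_a,\rho_b$ be the specializations with power sums
$p_n(\rho_a)=Nc_na^n$ and $p_n(\rho_b)=Mc_nb^n$. We define a measure of total
mass one on partitions by
\begin{equation}
W(\nu)=\exp\Big(-MN\sum_{n\ge1}\frac{c_n^2(ab)^n}{n}\Big)
s_\nu(\rho_a)s_\nu(\rho_b).
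\end{equation}
Both $\P$ and $W$ depend on $a,b$ only through $ab$, so we may take $a=b<1$.
The Cauchy-Schwarz inequality and the Cauchy identity then give
\begin{equation}\label{tv}
\sum_\nu|W(\nu)|\,r^{|\nu|}<\infty\qquad\text{for }0<r<1/(ab).
\end{equation}

\noindent{\bf Remark.}
The measure $W$ is positive if $t\in\{0,q,q^2,\dots\}$ or $M=N$, and these
cases are accessible to the usual theory of Schur measures. In general it is
not positive. For instance, if $M=1$ then
$s_{(1,1)}(\rho_b)=b^2(1-t)(q-t)/((1-q)(1-q^2))$, so $W((1,1))<0$ for $t>q$
and large $N$.

\begin{proposition}\label{fermi}
For all $q,t\in[0,1)$,
\begin{equation}\label{fermieq}
\E\,[\O_k(\lambda)]=D(k):=\sum_\nu W(\nu)\prod_{i\ge1}f_F(\nu_i-i+1-k).
\end{equation}
\end{proposition}

\noindent{\bf Proof.}
We first recall the argument of~\cite{Bo}, for Macdonald functions with
parameters $(\mathsf q,\mathsf t)$. The Cauchy identity reads
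\[
\Pi:=\sum_\kappa P_\kappa(\rho)Q_\kappa(\rho')
=\exp\sum_{n\ge1}\frac1n\frac{1-\mathsf t^n}{1-\mathsf q^n}\,
p_n(\rho)p_n(\rho').
\]
Take $\rho=(x_1,\dots,x_r)$. Macdonald's operator~\cite[VI.3--4]{Ma} has the
form $\sum_Iu^{|I|}A_I(x;\mathsf t)\prod_{i\in I}T_i$, where $T_i$ multiplies
$x_i$ by $\mathsf q$ and $A_I$ does not involve $\mathsf q$. Its eigenvalue on
$P_\kappa$ is $\prod_{j\le r}(1+u\,\mathsf q^{\kappa_j}\mathsf t^{r-j})$. The
ratio $T_i\Pi/\Pi=\exp(-\sum_n(1-\mathsf t^n)x_i^np_n(\rho')/n)$ does not
involve $\mathsf q$ either. Apply the operator to $\Pi$ and put
$\zeta=u\mathsf t^r$. We find that the formal series
\begin{equation}\label{indep}
\frac1\Pi\sum_\kappa P_\kappa(\rho)Q_\kappa(\rho')
\prod_{j\ge1}\frac{1+\zeta\,\mathsf q^{\kappa_j}\mathsf t^{-j}}
{1+\zeta\,\mathsf t^{-j}}
\end{equation}
is independent of $\mathsf q$. Since $r$ is arbitrary, this is an identity of
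symmetric functions, and any specializations may be substituted.

Let $q,t>0$. We take $\mathsf t=q$, $\zeta=q^{k+1/2}$,
$p_n(\rho)=(-1)^{n-1}p_n(\rho_a)$ and $p_n(\rho')=(-1)^{n-1}p_n(\rho_b)$, and
compare two values of $\mathsf q$.

For $\mathsf q=t$, the duality~\cite[VI.(5.1)]{Ma} gives
$P_\kappa(\rho)Q_\kappa(\rho')/\Pi=\P(\lambda)$ with $\lambda=\kappa'$. The
product in \eqref{indep} equals $(-\zeta;q)_\infty\O_k(\lambda)$.

For $\mathsf q=q$, we get $P_\kappa(\rho)Q_\kappa(\rho')/\Pi=W(\nu)$ with
$\nu=\kappa'$. Writing the product over the boxes of $\nu$ and collecting them
by rows, we have
\[
\prod_{(i,j)\in\nu}\frac{1+\zeta q^{i-j}}{1+\zeta q^{i-1-j}}
=\prod_{i\ge1}\frac{1+\zeta q^{i-1}}{1+\zeta q^{i-1-\nu_i}}
=(-\zeta;q)_\infty\prod_{i\ge1}f_F(\nu_i-i+1-k).
\]

This proves \eqref{fermieq} as an identity of power series in $ab$. Its
coefficients are continuous in $(q,t)\in[0,1)^2$, so $q=0$ and $t=0$ are
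included. Finally, the sums on both sides converge absolutely for $ab<1$,
because $0\le\O_k\le1$ and \eqref{tv} holds.
\qed

\smallskip
Secs.~\ref{s3}--\ref{s5} are devoted to the following statement.

\begin{proposition}\label{limit}
Under the assumptions of Theorem~\ref{main},
$D(\lfloor\mu+\sigma s\rfloor)\to F_2(s)$ for every $s\in\R$.
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{main}.}
All factors in \eqref{obs} lie in $[0,1]$. If $\lambda_1\le k$, then
$1-\O_k\le\sum_{j\le\lambda_1}q^{k-j+1/2}\le q^{k-\lambda_1}/(1-q)$. If
$\lambda_1>k$, each factor with $k<j\le\lambda_1$ is at most $(1+t)/2$. Hence,
for $\epsilon>0$,
\[
\P(\lambda_1\le k-\epsilon\sigma)-\frac{q^{\epsilon\sigma}}{1-q}
\ \le\ D(k)\ \le\
\P(\lambda_1\le k+\epsilon\sigma)+\Big(\frac{1+t}2\Big)^{\epsilon\sigma}.
\]
Both error terms tend to zero under (A) and under (B). The theorem follows from
Proposition~\ref{limit} and the continuity of $F_2$.
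\qed

\section{A Fredholm determinant formula}\label{s3}
We introduce
\begin{equation}
h(z)=\frac1{e^z-1},\qquad \varphi(z)=h(z)-h(z+\alpha),\qquad
\ell(z)=\log\frac{e^z-t}{e^z-1},
\end{equation}
so that $\ell'=-\varphi$. Expanding $1/(1-q^n)$, we have
\begin{equation}\label{tower}
f(z)=\sum_{j\ge0}\varphi(z+j\eta),\qquad
\Phi(z):=\sum_{n\ge1}\frac{c_n}ne^{-nz}=\sum_{j\ge0}\ell(z+j\eta).
\end{equation}
Here and below a term with an infinite argument is zero. The action is
\begin{equation}\label{defH}
H(z)=M\Phi(z)-N\Phi(\gamma-z)+\mu z,\qquad
H'(z)=\mu-Mf(z)-Nf(\gamma-z).
\end{equation}
By \eqref{tower}, $H'$ and $\Re H$ extend to the cylinder
$\mathbb C/2\pi i\Z$, with singularities only on $(-\infty,0]$ and
$[\gamma,\infty)$. The same is true of $e^{\pm(H(z)-\mu z)}$. Moreover
\begin{equation}\label{crit}
H'(\theta)=H''(\theta)=0,\qquad H'''(\theta)=-2\sigma^3 .
\end{equation}

We also need the transform $S(\xi)=\sum_{x\in\Z}(1-f_F(x))e^{-x\xi}$, which
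converges for $0<\Re\xi<\eta$. For $q=0$ it equals $h(\xi)$. For $q>0$, Poisson
summation gives
\begin{equation}\label{S}
S(\xi)=e^{-\xi/2}\sum_{m\in\Z}(-1)^m
\frac{\pi/\eta}{\sin(\pi(\xi+2\pi im)/\eta)} .
\end{equation}
Thus $S$ is meromorphic on the cylinder, with simple poles at $j\eta$,
$j\in\Z$, of residue $(-\sqrt q)^j$. If $\Re\xi$ is bounded, then uniformly
under (A) or (B),
\begin{equation}\label{Sbound}
|S(\xi)|\le C+C/{\rm dist}(\xi,\eta\Z+2\pi i\Z).
\end{equation}

By a \emph{graph} we mean a closed curve $\{X(Y)+iY:|Y|\le\pi\}$ on the
cylinder, oriented upward, where $X$ is Lipschitz and $X(0)=\theta$.

\begin{lemma}\label{fred}
Let $\C$ be a graph and $0<\epsilon<\min(\eta,\gamma-\theta)$. Then
\begin{gather}
D(k)=\sum_{n\ge0}\frac{(-1)^n}{n!}\int_{\C^n}
\det\big(L(v_i,v_j)\big)_{i,j=1}^n\prod_{i=1}^n\frac{dv_i}{2\pi i},
\label{series}\\
L(v,v')=\int_{\C+\epsilon}\frac{dw}{2\pi i}\,
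e^{H(v)-H(w)-(k-\mu)(w-v)}\frac{S(w-v)}{1-e^{v'-w}} .\label{L}
\end{gather}
\end{lemma}

\noindent{\bf Proof.}
Okounkov's theorem~\cite{Ok} states that the correlation functions of the set
$\{\nu_i-i+1\}$ under a Schur measure are the minors of a double contour
integral. In our notation, and up to conjugation, the kernel is
\[
K(x,y)=\int\frac{dv}{2\pi i}\int\frac{dw}{2\pi i}\,
\frac{e^{H(v)-H(w)+(y-\mu)v-(x-\mu)w}}{1-e^{v-w}},
\]
where $v$ and $w$ run over the circles $\Re v=\theta$ and
$\Re w=\theta+\epsilon$. The theorem is an identity of power series. It does
not use positivity, and by \eqref{tv} it applies to $W$.

Expand the product in \eqref{fermieq} in the quantities $1-f_F$. The expansion
converges absolutely by \eqref{tv}, since at most $\sqrt{|\nu|}$ of the numbers
$\nu_i-i+1$ are positive. We obtain
\[
D(k)=\sum_{n\ge0}\frac{(-1)^n}{n!}\sum_{x\in\Z^n}
\det\big(K(x_i,x_j)\big)\prod_{i=1}^n\big(1-f_F(x_i-k)\big).
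\]
Expand the determinants and sum over $x$ under the integrals, which is allowed
because $0<\Re(w-v)<\eta$. This gives \eqref{series} for the circle
$\Re v=\theta$.

The $n$th term is a $2n$-fold integral. We deform the circle into $\C$ through
graphs $\C_\tau$, keeping the $w$ variables on $\C_\tau+\epsilon$. The real
axis is crossed only at $\theta$ and $\theta+\epsilon$. If a difference
$w_i-v_j$ is real, it equals $\epsilon$. So no singularity is met and the
integral is unchanged.
\qed

\section{Construction of the contours}\label{s4}
The measure \eqref{mac} is symmetric under $(a,N)\leftrightarrow(b,M)$, and so
are $\mu,\sigma$ and $D$. From now on we assume $M\le N$. Since
$M|f'(\theta)|=N|f'(\gamma-\theta)|$ and $|f'|$ is decreasing, this means
\begin{equation}\label{side}
\theta\le\gamma-\theta .
\end{equation}
In this section $M$ and $N$ may be any positive reals. We write $z=X+iY$ with
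$0<Y\le\pi$.

The variable $w$ will run over a circle, and for it the following fact is
enough. Its proof is in Appendix~\ref{app}.

\begin{lemma}\label{circle}
$\Re H(\theta+iY)\ge H(\theta)$.
\end{lemma}

For the variable $v$ we need more, because the poles $w=v+j\eta$ will be
crossed.

\begin{proposition}\label{curve}
There is a smooth function $X(Y)$ on $[0,\pi]$, equal to $\theta-Y/\sqrt3$ for
small $Y$, with the following property. Every point $v=X(Y)+iY$ with $Y>0$
satisfies $\Re v<\theta$ and
\begin{align}
&\Re H(v)<H(\theta),\label{c1}\\
&\Re H(v)<\Re H(v+j\eta)\quad\text{for all $j\ge1$ with }\Re v+j\eta\le\theta .
\label{c2}
\end{align}
If $q=t=0$, then in addition $\Re H'>0$ on the segment from $v$ to
$\theta+iY$.
\end{proposition}

We study $\Re H$ on one horizontal line at a time. Its derivative along the
line is
\begin{equation}\label{ReH}
\Re H'(z)=M\big[f(\theta)-\Re f(z)\big]+Nr(z),\qquad
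r(z)=f(\gamma-\theta)-\Re f(\gamma-z).
\end{equation}
The coefficients $c_n$ are positive, so $r(z)>0$ for $X\le\theta$. In
particular $\Re H'(\theta+iY)>0$.

Put $X_*=\log\frac{1+t}2<0$ and
\[
\D=\{z:\ X>0,\ (e^X+te^{-X})\cos Y\ge1+t\}.
\]
A point of $\D$ remains in $\D$ when it is moved to the right or downward.

\begin{lemma}\label{region}
Let $X\ge X_*$.
\begin{itemize}
\item[(i)] $\Re\varphi(z)\ge0$ if and only if $z\in\D$.
\item[(ii)] If $z\in\D$, then $\partial_Y\Re f(z)<0$.
\item[(iii)] If $\Re f(z)>f(\theta)$, then $X<\theta$ and $\theta+iY\in\D$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.}
(i) We have $(1-t)/\varphi(z)=e^z+te^{-z}-(1+t)$. Take real parts, and note
that $e^X+te^{-X}\le1+t$ for $X_*\le X\le0$.

(ii) Let $p(X)=\sinh X/(\cosh X-\cos Y)$, with $p(\infty)=1$. Then
$2\Re\varphi(z)=p(X)-p(X+\alpha)$, and
\[
-2\partial_Y\Re\varphi(z)=\sin Y\left[\frac{p(X)}{\cosh X-\cos Y}
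-\frac{p(X+\alpha)}{\cosh(X+\alpha)-\cos Y}\right].
\]
In $\D$ we have $Y<\pi/2$ and $p(X)\ge p(X+\alpha)>0$, so this is positive.
Now sum over the points $z+j\eta\in\D$.

(iii) Since $\Re f(z)>0$, some point $z+j\eta$ lies in $\D$. Take the smallest
such $j\ge0$. The earlier terms of \eqref{tower} have negative real part, so
\[
f(X+j\eta)\ge\Re f(z+j\eta)\ge\Re f(z)>f(\theta).
\]
Hence $X+j\eta<\theta$, and both claims follow.
\qed

\smallskip
We call a height $Y$ \emph{low} if $\Re H'(X+iY)\le0$ for some
$X\in[X_*,\theta]$, and we then denote the largest such $X$ by $X_0(Y)<\theta$.
The other heights are called \emph{high}. They form an open subset of
$(0,\pi]$.

\begin{lemma}\label{low}
If $Y$ is low, then $\Re H(X_0(Y)+iY)<H(\theta)$.
\end{lemma}

\noindent{\bf Proof.}
Let $z=X_0+iY$. By \eqref{ReH} we have $\Re f(z)>f(\theta)$, so
$\theta+iY\in\D$.

We claim that $z\in\D$. Otherwise $\Re\varphi(z)<0$, and therefore
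$\Re f(z+\eta)>\Re f(z)>f(\theta)$. By Lemma~\ref{region}(iii),
$X_0+\eta<\theta$. By \eqref{side}, $\gamma-X_0-\eta+iY\in\D$. Thus
\[
\Re H'(z+\eta)-\Re H'(z)=M\Re\varphi(z)-N\Re\varphi(\gamma-z-\eta)<0,
\]
which contradicts the maximality of $X_0$.

Consequently the rectangle $[X_0,\theta]\times(0,Y]$ lies in $\D$. By
\eqref{side}, so does its image under $\xi\mapsto\gamma-\bar\xi$.
Lemma~\ref{region}(ii) gives
\begin{equation}\label{ImH}
-\Im H''=\partial_Y\Re H'>0\qquad\text{on the rectangle.}
\end{equation}

For $x\in[X_0,\theta)$ we have $H'(x)<0$ and $\Re H'(x+iY)\ge0$. So there is a
unique $y(x)\in(0,Y]$ with $\Re H'(x+iy(x))=0$. The function $y$ is smooth,
$y(X_0)=Y$, and $y(x)<Y$ for $x>X_0$. Also $y(x)\to0$ as $x\to\theta$, because
$\Re H'>0$ on the right side of the rectangle.

Write $H'(x+iy(x))=i\tau(x)$, so that $\tau(x)\to0$ as $x\to\theta$.
Differentiating gives $H''\cdot(1+iy')=i\tau'$. Hence
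$\tau'=(1+y'^2)\Im H''<0$ by \eqref{ImH}. We integrate $H'$ along the graph of
$y$ and then integrate by parts:
\[
\Re H(z)-H(\theta)=\int_{X_0}^\theta\tau y'\,dx
=\int_{X_0}^\theta\tau'(x)\,\big(Y-y(x)\big)\,dx<0 .
\]
\qed

\smallskip
At a high height, $\Re H$ is increasing on $[X_*,\theta]$, but further to the
left it may oscillate. The next lemma controls these oscillations.

\begin{lemma}\label{high}
As $X\to-\infty$, $\Re H(X+iY)\to-\infty$, locally uniformly in
$Y\in(0,\pi]$. If $Y$ is high, then
\begin{itemize}
\item[(i)] $\Re H(z)<\Re H(z+\eta)$ whenever $X+\eta\le\theta$;
\item[(ii)] $\Re H(z)\le\Re H(X_*+iY)$ whenever $X\le X_*$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.}
Let $X\le X_*$. Then $\Re e^z\le(1+t)/2$, that is, $\Re\ell(z)\le0$. If $q=0$,
then $\Phi=\ell$ and the first assertion follows from \eqref{defH}. If $q>0$,
then $\int_0^\eta f(z+s)\,ds=\ell(z)$, and \eqref{ReH} gives
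\[
\Re H(z+\eta)-\Re H(z)\ge M\eta f(\theta)
\qquad(X\le X_*,\ X+\eta\le\theta).
\]
This proves the first assertion, and also (i) for $X\le X_*$. For $X>X_*$,
(i) holds by the definition of a high height.

For (ii) we first note that
\begin{equation}\label{ell}
\Re\ell(z)\le\Re\ell(X_*+iY)\qquad(X\le X_*).
\end{equation}
Indeed, on $\frac12\log t\le X\le X_*$ we have
$\partial_X\Re\ell=-\Re\varphi>0$, by the formula for $1/\varphi$ above. To the
left of this interval, the identity
$|e^z-t|^2-t|e^z-1|^2=(1-t)(e^{2X}-t)$ shows that $\Re\ell$ is smaller than at
its left endpoint.

By (i) we may assume $X\ge X_*-\eta$. Write $\xi=x+iY$. From
$f(\xi)=-\ell'(\xi)+f(\xi+\eta)$, \eqref{ReH} and \eqref{ell}, we get
\[
\Re H(X_*+iY)-\Re H(z)\ge\int_X^{X_*}
\Big\{M\big[f(\theta)-\Re f(\xi+\eta)\big]+Nr(\xi)\Big\}\,dx .
\]
The integrand is positive if $\Re f(\xi+\eta)\le f(\theta)$. Otherwise
Lemma~\ref{region}(iii) applies to $\xi+\eta$, so $x+\eta<\theta$ and
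$\theta+iY\in\D$. By \eqref{side},
$r(\xi)-r(\xi+\eta)=\Re\varphi(\gamma-\xi-\eta)\ge0$. The integrand is then at
least $\Re H'(\xi+\eta)$, which is positive because $Y$ is high.
\qed

\smallskip
\noindent{\bf Proof of Proposition~\ref{curve}.}
Define
\[
J(Y)=\begin{cases}
\{X\in(X_0(Y),\theta):\ \Re H(X+iY)<H(\theta)\},&Y\text{ low},\\
\{X<\theta:\ \Re H(x+iY)<H(\theta)\text{ for all }x\le X\},&Y\text{ high}.
\end{cases}
\]
By Lemmas~\ref{low} and~\ref{high}, $J(Y)$ is a nonempty interval, and
$v=X+iY$ satisfies \eqref{c1} and \eqref{c2} for every $X\in J(Y)$. For
$q=t=0$ we have $\Re f(z)=\Re h(z)<0$ when $X\le0$, so the additional assertion
holds too. It remains to choose $X(Y)\in J(Y)$ smoothly.

We use the following criterion. Suppose that $X_*\le X<\theta$, that
$\Re H'>0$ on $[X,\theta]+iY$, and that $\Re H(X+iY)<H(\theta)$. Then
$X\in J(Y)$. This is clear if $Y$ is low, and it follows from
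Lemma~\ref{high}(ii) if $Y$ is high.

By \eqref{crit}, the criterion shows that $\theta-Y/\sqrt3\in J(Y)$ for small
$Y$. Its hypotheses are open in $Y$. So if $Y_0$ is low and $X\in J(Y_0)$, then
$X\in J(Y)$ for all $Y$ near $Y_0$. The same is true if $Y_0$ is high, because
nearby heights are high and $\Re H\to-\infty$ locally uniformly.

Thus every height has a neighborhood on which a smooth selection exists. The
sets $J(Y)$ are convex, so a partition of unity glues these selections
together.
\qed

\section{The scaling limit}\label{s5}
We now prove Proposition~\ref{limit}. Let $k=\lfloor\mu+\sigma s\rfloor$. It
suffices to consider subsequences along which $M/N\to\kappa\in(0,1]$. The
constants $c,C>0$ below may depend on $s$ but not on $N$, and $N$ is large.

\subsection{Estimates on the contours}
Under (A), take the curve of Proposition~\ref{curve} for $(q,t)$ and
$(M,N)=(\kappa,1)$.

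Under (B), the sum
$f(z)=-\sum_{j\ge0}\int_0^\alpha h'(z+j\eta+u)\,du$ is a Riemann sum with
$\alpha/\eta=\beta/2$. So $f\to(\beta/2)h$ locally uniformly off
$(-\infty,0]+2\pi i\Z$. Up to the factor $\beta/2$, the limiting action is that
of $q=t=0$ and $(M,N)=(\kappa,1)$, and we take the curve for these values.

In both cases $\theta$ converges to the critical point of the limiting action.
We translate the curve horizontally so that it starts at $\theta$, and add its
complex conjugate. This gives a graph $\C$.

For $v\in\C$ write $d=|v-\theta|$. We claim that
\begin{align}
\Re H(v)-H(\theta)&\le-c\sigma^3d^3,\label{e1}\\
\Re H(v)-\Re H(v+j\eta)&\le-c\sigma^3d^2j\eta
\qquad(j\ge1,\ \Re v+j\eta\le\theta).\label{e2}
\end{align}
Near $\theta$ we have $H'(z)=-\sigma^3(z-\theta)^2(1+O(|z-\theta|))$, uniformly
in $N$. This gives both bounds for $d\le\delta$, with $\delta$ small and fixed,
because the horizontal segments in question lie in the sectors
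$\pi/2\le|\arg(z-\theta)|\le2\pi/3$.

For $d\ge\delta$ we use compactness and the convergence of $H'/N$. The bound
\eqref{e1} follows from \eqref{c1}. Under (A), \eqref{e2} follows from
\eqref{c2}, in which only finitely many $j$ occur. Under (B), it follows from
the last assertion of Proposition~\ref{curve}.

For $X$ near $\theta$ and $|Y|\le\pi$, \eqref{deff} gives
\begin{align*}
\Re H'(X+iY)&=H'(X)+\sum_{n\ge1}c_n\big(Me^{-nX}+Ne^{-n(\gamma-X)}\big)
(1-\cos nY)\\
&\ge cNY^2-CN(X-\theta)^2 .
\end{align*}
Integrating from $\theta$ and using Lemma~\ref{circle}, we obtain
\begin{equation}\label{e3}
\Re H(X+iY)\ge H(\theta)-C+c\sigma^3(X-\theta)Y^2
\qquad(\theta\le X\le\theta+3/\sigma).
\end{equation}

\subsection{The asymptotics of the kernel}
Apply Lemma~\ref{fred} with $\epsilon<1/\sigma$, and fix $v,v'\in\C$. Since
$\sigma\eta\to\infty$, one of the numbers $\theta+1/\sigma$ and
$\theta+3/\sigma$ is at distance at least $1/\sigma$ from $\Re v+\eta\Z$. Call
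it $X_v$. We move the contour in \eqref{L} to the circle $\Re w=X_v$. The only
poles crossed are the points $v+j\eta$, so
\begin{align}
L(v,v')={}&\int_{\Re w=X_v}\frac{dw}{2\pi i}\,
e^{H(v)-H(w)-(k-\mu)(w-v)}\frac{S(w-v)}{1-e^{v'-w}}\notag\\
&-\sum_{j\ge1:\ \Re v+j\eta<X_v}(-\sqrt q)^j\,
\frac{e^{H(v)-H(v+j\eta)-(k-\mu)j\eta}}{1-e^{v'-v-j\eta}} .\label{Lres}
\end{align}

In the integral, $|S(w-v)|$ and $1/|1-e^{v'-w}|$ are both $O(\sigma)$, by
\eqref{Sbound} and the choice of $X_v$. Also $|k-\mu|\le C\sigma$. By
\eqref{e1} and \eqref{e3}, the integral is at most
$C\sigma\exp(-c\sigma^3d^3+C\sigma d)$ in modulus.

The sum is empty unless $d\ge\eta/2$, and in that case $\sigma d\to\infty$.
Since $\C$ is a Lipschitz graph, the denominators have modulus at least
$c\min(\eta,1)\ge c/\sigma$. By \eqref{e2}, the terms with
$\Re v+j\eta\le\theta$ contribute at most
\[
C\sigma\sum_{j\ge1}\exp\big(-j\sigma\eta\,(c\sigma^2d^2-C)\big)
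\le C\sigma e^{-\sigma d}.
\]
There is at most one further term. By \eqref{e1} and \eqref{e3} it obeys the
same bound as the integral. Altogether,
\begin{equation}\label{dom}
|L(v,v')|\le C\sigma e^{-\sigma|v-\theta|}\qquad(v,v'\in\C).
\end{equation}

Now let $v=\theta+\tilde v/\sigma$ and $v'=\theta+\tilde v'/\sigma$, where
$\tilde v,\tilde v'$ are fixed points of the contour $\tilde\C$ formed by the
rays $\arg\tilde v=\pm2\pi/3$. For large $N$ we can take
$X_v=\theta+1/\sigma$, and the sum in \eqref{Lres} is empty. By \eqref{S} and
$\sigma\eta\to\infty$, we have $\sigma^{-1}S(\xi/\sigma)\to1/\xi$. Using
\eqref{crit}, with the domination provided by \eqref{e3}, we find
\begin{equation}\label{Lt}
\frac1\sigma L(v,v')\longrightarrow\tilde L(\tilde v,\tilde v')
=\int_{1+i\R}\frac{dw}{2\pi i}\,
\frac{e^{w^3/3-\tilde v^3/3-s(w-\tilde v)}}{(w-\tilde v)(w-\tilde v')} .
\end{equation}

By \eqref{dom} and Hadamard's inequality, the $n$th term of \eqref{series} is
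at most $C^nn^{n/2}/n!$, and dominated convergence applies to each term and to
the sum. Hence $D(k)$ converges to the Fredholm series of $\tilde L$ on
$\tilde\C$.

Finally we write
$e^{-s(w-\tilde v)}/(w-\tilde v)=\int_s^\infty e^{-x(w-\tilde v)}dx$ and
exchange the integrations, as in the proof of Lemma~\ref{fred}. The series
becomes the Fredholm determinant on $L^2(s,\infty)$ with kernel
\[
\int_{\tilde\C}\frac{dv}{2\pi i}\int_{1+i\R}\frac{dw}{2\pi i}\,
\frac{e^{w^3/3-xw-v^3/3+yv}}{w-v}=K_{\rm Ai}(x,y).
\]
This is $F_2(s)$. Proposition~\ref{limit}, and with it Theorem~\ref{main}, is
proved.
\qed

\section{Conclusion}\label{s6}
We have shown that the first row of the Macdonald measure \eqref{mac} has GUE
Tracy-Widom fluctuations throughout the square $0\le q,t<1$. The parameters
enter only through the numbers $c_n$, which determine the centering and the
scale. The measure is not assumed to be determinantal. What is used is that one
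family of its observables is computed by a signed determinantal measure, as
happens for the O'Connell-Yor polymer in~\cite{IS}.

Several questions remain. The logarithm in assumption (B) is needed only to
pass from $\O_k$ to an indicator function, and we expect that it can be
removed. We do not treat the window $1-q\asymp N^{-1/3}$, where a crossover
between the Tracy-Widom laws of index $\beta$ and of index $2$ should take
place. The observables $\O_k$ do not give the joint law of several rows.
Lastly, Lemma~\ref{region} uses that the variables $b$ are all equal, so
general specializations would need a further idea.

\appendix
\section{Proof of Lemma~\ref{circle}}\label{app}
For $x>0$ let $I(x)=-\Im f(x+iY)$. By \eqref{defH},
\[
\partial_Y\Re H(\theta+iY)=NI(\gamma-\theta)-MI(\theta).
\]
Recall that $M|f'(\theta)|=N|f'(\gamma-\theta)|$ and
$\theta\le\gamma-\theta$. It is therefore enough to show that $I(x)/|f'(x)|$
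is nondecreasing in $x$.

By \eqref{tower}, $f(z)=-\int_0^\infty h'(z+u)m(u)\,du$, where $m(u)$ is the
number of $j\ge0$ with $j\eta\le u<j\eta+\alpha$. From
$-h'(z)=1/(2\cosh z-2)$ we compute
\[
\Im h'(x+iY)=h''(x)R(x),\qquad
R(x)=\sin Y\left(\frac{\cosh x-1}{\cosh x-\cos Y}\right)^2 .
\]
Thus $I(x)/|f'(x)|$ is the mean of $R(x+u)$ when $u$ has density proportional
to $h''(x+u)m(u)$.

The function $R$ is nondecreasing. The function $h''(x)=\sum_nn^2e^{-nx}$ is
log-convex, so $h''(x'+u)/h''(x+u)$ increases with $u$ for $x'>x$. Hence the
law of $u$ increases stochastically with $x$, and the mean of $R(x+u)$ is
nondecreasing.
\qed

\end{document}
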